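\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref,tikz}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\osc}{osc}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\epsilon}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}

\title[Stable Naked Singularities]{Stable Naked Singularities for\\ the Einstein-scalar field System\\ Under Spherical Symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
When a massless scalar field collapses under spherical symmetry, the first singularity appears at the center. We ask whether it has to be hidden. For every sufficiently small $\al>0$ we exhibit a set of $C^{1,\al}$ initial data, open in the ordinary H\"older norm, all of which form naked singularities. Weak cosmic censorship is therefore false in this class. We also treat absolutely continuous data, for which Christodoulou proved that censorship is generic. There we show that locally naked singularities are dense among collapsing data, so that having a spacelike singular boundary is never a stable property. No self-similar background is used. We end with a case study of the Weierstrass function as initial datum.
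\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
Christodoulou's work on gravitational collapse concerns the system
\begin{equation}\label{ES}
\mathrm{Ric}_{\mu\nu}=2\,\partial_\mu\phi\,\partial_\nu\phi,\qquad \Box_g\phi=0,\qquad
g=-\Omega^2(u,v)\,du\,dv+r^2(u,v)\,g_{\mathbb S^2}.
\end{equation}
We take the center to be $\Gamma=\{u=v\}$ and normalize $r(0,v)=v$ on the initial outgoing cone $\{u=0\}$. The free datum is the function
\[
h_0(v)=\partial_v(r\phi)(0,v),\qquad v\ge0 .
\]

In \cite{C91} Christodoulou showed that a trapped region ends at a spacelike singular boundary $\mathcal B$, as in the left diagram below. An and Zhang \cite{AZ} proved that the curvature near each point of $\mathcal B$ is bounded by a power of $1/r$. These results leave aside the first singular point $b_0$ on $\Gamma$. This point decides cosmic censorship for \eqref{ES}, since a Cauchy horizon $\mathcal{CH}$ may issue from it, as in the right diagram.

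\begin{center}
\begin{tikzpicture}[scale=0.62]
\draw[thick] (0,0)--node[left]{$\Gamma$}(0,4);
\draw[thick] (0,0)--node[below,sloped]{$u=0$}(4.5,4.5);
\draw[dashed] (4.5,4.5)--node[above right]{$\mathcal I^+$}(3.3,5.7);
\draw[very thick] (0,4)--node[above]{$\mathcal B$}(3.3,5.7);
\draw (0,2.4)--(3.3,5.7);
\draw[fill=white] (0,4) circle (3pt) node[left]{$b_0$};
\begin{scope}[xshift=9cm]
\draw[thick] (0,0)--node[left]{$\Gamma$}(0,4);
\draw[thick] (0,0)--node[below,sloped]{$u=0$}(4.5,4.5);
\draw[dashed] (4.5,4.5)--node[above right]{$\mathcal I^+$}(2.5,6.5);
\draw[dotted,thick] (0,4)--node[above,sloped]{$\mathcal{CH}$}(2.5,6.5);
\draw (2,2)--node[above,sloped]{$v=v_*$}(0,4);
\draw[fill=white] (0,4) circle (3pt) node[left]{$b_0$};
\end{scope}
\end{tikzpicture}
\end{center}

Christodoulou found examples of the second kind \cite{C94}. He then proved \cite{C99} that they have positive codimension when $h_0$ has bounded variation or is absolutely continuous. His proof adds a perturbation with a very poor modulus of continuity, which the blue shift at $b_0$ turns into trapped surfaces. Two questions remain. \textit{Does censorship survive if a H\"older modulus is imposed on the data? And in Christodoulou's own class, is the left diagram stable?} We answer both in the negative, the first for small H\"older exponents.

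Section \ref{settings} shows that \eqref{ES} is locally well posed for $h_0\in C^\al$, that is, for $r\phi\in C^{1,\al}$. Let $v_*=v_*(h_0)$ be the supremum of those $V$ for which the solution exists on the triangle $\{0\le u\le v\le V\}$. If $v_*<\infty$, we call $b_0=(v_*,v_*)$ the \textit{first singularity}.
\begin{itemize}
\item It is \textit{locally naked} if, for some $V>v_*$, the solution exists without trapped spheres on $\{u<v_*,\ v\le V\}$, and $(g,\phi)$ extends continuously, with $r>0$, across $\mathcal{CH}=\{u=v_*,\ v_*<v\le V\}$.
\item It is \textit{naked} if this holds for every $V$, if $r\to\infty$ along every outgoing cone, and if $\mathcal I^+$ is incomplete in the sense of \cite{C99b}.
\end{itemize}

Let $X^\al$ be the Banach space of functions on $[0,\infty)$ with finite norm
\[
\|h_0\|_\al=[h_0]_\al+\sup_{v\ge 0}\,(1+v)|h_0(v)|,\qquad [h_0]_\al=\sup_{v\ne v'}\frac{|h_0(v)-h_0(v')|}{|v-v'|^\al}.
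\]
These data have finite total mass. Write $\Var_I$ for the variance of a function with respect to normalized Lebesgue measure on an interval $I$. We call $w\in X^\al$ \textit{$c$-rough} if $w=0$ on $[0,1]$, $|w|\le\frac12$, $[w]_\al\le1$, and
\[
\Var_I w\ge c^2|I|^{2\al}\qquad\text{for every interval } I\subset[1,2].
\]

\begin{theorem}\label{stable}
For each $c\in(0,1)$ there are positive constants $\al_0,\delta,C_c$ with the following property. Let $0<\al\le\al_0$, let $w$ be $c$-rough, and let $\|y\|_\al\le\delta$. Then the solution of \eqref{ES} with datum
\[
h_0=\frac{8\sqrt\al}{c}\,(w+y)
\]
has a first singularity, with $1<v_*\le\frac32$, and this singularity is naked. The Hawking mass obeys $2m/r\le C_c\al$ everywhere. On the past cone $\{v=v_*,\ 1\le u<v_*\}$,
\begin{equation}\label{rates}
\frac{2m}{r}\ge\frac{\al}{C_c},\qquad \frac1{C_c}\le\frac{\partial_v r}{(v_*-u)^{\al}}\le C_c .
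\end{equation}
\end{theorem}

Section \ref{case} gives explicit $c$-rough functions, with $c=1/720$, for all small $\al$. Hence:

\begin{corollary}\label{wcc}
For every sufficiently small $\al>0$, a nonempty open subset of $X^\al$ consists of data forming naked singularities. Both weak and strong cosmic censorship fail for \eqref{ES} in $X^\al$.
\end{corollary}

\begin{remark}
At a regular point of $\Gamma$ one has $2m/r=O(r^{2\al})$ and the blue shift is finite. By \eqref{rates}, at $b_0$ the ratio $2m/r$ stays away from zero and the blue shift is infinite. These are the properties that mark a singularity in \cite{C93,C99}. The sectional curvature $2m/r^3$ is comparable to $\al r^{-2}$ on the past cone of $b_0$, while on approach to $\mathcal B$ it is at least of order $r^{-3}$.
\end{remark}

Our second result holds near an arbitrary collapsing solution.

\begin{theorem}\label{dense}
Let $f\in C^1[0,\infty)$ satisfy $v_*(f)<\infty$, and let $\ep_0>0$. There is a compactly supported function $p$, H\"older and absolutely continuous, smooth except at one point, and with $\int|p'|<\ep_0$, such that the datum $f+p$ has a locally naked first singularity. The solution is classical in the interior of the past of that singularity.
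\end{theorem}

Since $C^1$ data are dense among absolutely continuous data, we obtain:

\begin{corollary}\label{nointerior}
In the space of absolutely continuous data, with the total variation topology, every nonempty open set of data forming singularities contains a datum with a locally naked singularity. In particular, the set of data with the left diagram has empty interior, and the strong cosmic censorship theorem of \cite{C99} cannot be improved to hold on an open dense set.
\end{corollary}

\begin{remark}
The results have the following limits. The exponent $\al$ must be small. The data in Theorem \ref{stable} are nowhere differentiable on $[1,2]$, so there is no conflict with \cite{C99}. For such data the center need not be $C^2$ before $b_0$, as already for the linear wave equation. Theorem \ref{dense} is free of this feature, but it asserts no stability. We prove nothing about censorship in the $C^\infty$ topology.
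\end{remark}

\subsection{New Ingredients}
\begin{enumerate}
\item \textit{The mass ratio is a variance.} Let $\La=1/\partial_v r$ be the blue shift accumulated along an incoming ray. As long as the field is weak, we prove that
\[
\frac{2m}{r}(u,v)\approx\La^2(u,v)\,\Var_{[u,v]}h_0 ,
\]
with an error that does not grow with the number of scales crossed or with the size of $\La$. The proof compares two rays, using the logarithm of the ratio of their radii as the time variable.

\item \textit{The first singularity regulates its own strength.} If $h_0$ oscillates by $Nt^\al$ at scale $t$, the amplitude felt at $(u,v)$ is $A\approx N\La\,(v-u)^\al$. For rough data the formula above gives, schematically,
\[
\frac{d\log A}{d\tau}\approx A^2-\al,\qquad \tau=-\log r .
\]
The equilibrium $A\approx\sqrt\al$ is unstable, so one would expect a naked singularity to require fine tuning. However, every ray before $v_*$ reaches a regular point of the center, and therefore cannot have run away. This forces $A\lesssim\sqrt\al$ on all of them. The ray $v_*$ is singular, which forces $A\gtrsim\sqrt\al$ on it. The tuning is thus done by the position of $v_*$, which moves with the datum. The field never becomes strong enough to trap light.

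\item \textit{The blue shift can also uncover a singularity.} Near any first singularity, a perturbation of small total variation reaches the center with a prescribed size. We use this to start a weak cascade as in (2) just before the original singularity would have formed.
\end{enumerate}

\subsection{Background}
The equations we use were derived in \cite{C86}, and the theory of solutions of bounded variation is in \cite{C93}. The instability theorem of \cite{C99} was reproved by Liu and Li \cite{LL} and extended to charged fields by An and Tan \cite{AT}. Li \cite{Li} obtained instability from perturbations placed inside the past cone of the singularity. The idea of amplifying an interior perturbation, which we use in Section \ref{general} for the opposite purpose, is already present there.

Singh \cite{S1,S2} studied exterior perturbations of the self-similar examples of \cite{C94}, and linear waves on them, and found that stability depends on regularity. The closest work to Theorem \ref{stable} is that of Zheng \cite{Z}, based on Singh and Zheng \cite{SZ}. It states the nonlinear stability of those examples, for small self-similar parameter, in a \textit{localized} H\"older space whose elements are regular away from one fixed sphere. A ball in that space has empty interior in $X^\al$. We do not use this result, and our estimates do not cover the examples of \cite{C94}, for which $r\partial_r\phi$ is not small. The intermediate class $C^\al\cap BV$, listed as open in \cite{Z}, is not settled here. To our knowledge, Theorem \ref{stable} gives the first open set of naked singularities for \eqref{ES} in a standard function space, and Theorem \ref{dense} the first density result.

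Discretely self-similar exterior regions were constructed by Cicortas and Kehle \cite{CK}, and censorship in $2+1$ dimensions was proved by Cicortas \cite{Cic}. The way unstable cascades combine into a stable phenomenon in (2) is reminiscent of the blenders of Bonatti and D\'iaz \cite{BD}. The last step of Section \ref{general} is a standard shooting argument.

\section{Settings and Basic Control of Geometric Quantities}\label{settings}

\subsection{The reduced system}
A \textit{cone} is a level set of $u$ and a \textit{ray} is a level set of $v$. Put
\begin{gather*}
\la=\partial_v r,\qquad \nu=\partial_u r,\qquad \La=\la^{-1},\qquad h=\la^{-1}\partial_v(r\phi),\qquad \theta=h-\phi,\\
\mu=\frac{2m}{r}=1+4\Omega^{-2}\la\nu,\qquad \ka=\frac{\mu}{1-\mu}.
\end{gather*}
Following \cite{C86}, on each cone all quantities are determined by $\la>0$ and $h$:
\begin{equation}\label{constraints}
\begin{gathered}
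r=\int_u^v\la\,dv',\quad \phi=\frac1r\int_u^v h\la\,dv',\quad G=\exp\int_u^v\frac{\theta^2\la}{r}\,dv',\quad \bar G=\frac1r\int_u^vG\la\,dv',\\
1-\mu=\bar G/G,\qquad \nu=-\la(u,u)\bar G,\qquad \Omega^2=4\la(u,u)\la G .
\end{gathered}
\end{equation}
The evolution equations are
\begin{equation}\label{evolution}
\partial_u\log\la=-K,\qquad \partial_uh=K\theta,\qquad K=\la(u,u)\frac{G-\bar G}{r}=\frac{\ka|\nu|}{r}.
\end{equation}
They are invariant under $h\mapsto h+\text{const}$, under scaling of $r$, and under applying the same increasing $C^1$ reparametrization to $u$ and $v$.

For $U\le V$ let $D(U,V)=\{0\le u\le U,\ u\le v\le V\}$. A \textit{solution} on $D(U,V)$ is a continuous pair $(\la,h)$, with $\la>0$ and $\sup_u[h(u,\cdot)]_\al<\infty$, which satisfies \eqref{evolution} in integrated form along the rays. In particular $0\le\mu<1$, so there are no trapped spheres.

\subsection{Local existence}
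\begin{proposition}\label{local}
Let $0<\al\le\frac14$. Prescribe on $u=0$ a continuous $\la_0>0$ and $h_0\in C^\al[0,V]$.
\begin{itemize}
\item[(a)] There is a unique solution on $D(U,V)$, for some $U>0$ depending only on $\al$ and on upper bounds for $V$, $\|\log\la_0\|_\infty$ and $[h_0]_\al$. (If this $U$ exceeds $V$, read $U=V$.)
\item[(b)] If $h_0\in C^\beta$ with $\al\le\beta\le1$, then $[h(u,\cdot)]_\beta\le2[h_0]_\beta$ on the same domain.
\item[(c)] Suppose a solution exists on some $D(U,V)$, and $h_0^n\to h_0$ uniformly with $[h^n_0]_\al$ bounded. For large $n$ the corresponding solutions exist on $D(U,V)$, and they converge uniformly.
\end{itemize}
\end{proposition}

\begin{proof}
We iterate the integrated form of \eqref{evolution} on the set of continuous pairs with
\[
\|\log\la\|_\infty\le\|\log\la_0\|_\infty+1,\qquad [h(u,\cdot)]_\al\le2[h_0]_\al .
\]
This set is closed under uniform convergence. With $s=v-u$, formulas \eqref{constraints} give
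\[
r\sim s,\qquad|\theta|\lesssim s^\al,\qquad|\partial_v\phi|\lesssim s^{\al-1},\qquad|K|\lesssim s^{2\al-1},\qquad|\partial_vK|\lesssim s^{2\al-2}.
\]
Let $u<v'<v$, $t=v-v'$ and $s'=v'-u$, and let a prime denote the value at $(u,v')$. Then
\[
|K-K'|\lesssim\min(1,t/s')\,s'^{\,2\al-1},\qquad|\theta|\lesssim[h]_\beta(s'+t)^\beta,\qquad|\theta-\theta'|\lesssim[h]_\beta\,t^\beta,
\]
and so $|K\theta-K'\theta'|\lesssim[h]_\beta\,t^\beta s'^{\,2\al-1}$. Integration in $u$ gains a factor $U^{2\al}$. For small $U$ the iteration therefore preserves the set, and also the bound in (b).

If two pairs $(\log\la,h)$ differ by at most $d$ in the supremum norm, then the differences of $r$, $\theta$, $G$, $\bar G$ are respectively $O(sd)$, $O(d)$, $O(s^\al d)$, $O(s^\al d)$. Those of $K$ and $K\theta$ are thus $O(s^{\al-1}d)$, which is integrable along rays. So the iteration contracts in the supremum norm. This proves (a) and (b), and gives Lipschitz dependence on the data in that norm.

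For (c), use (a) with exponent $\al/2$ and (b) with $\beta=\al$. On every cone reached, the solutions converge uniformly and are bounded in $C^\al$, so they converge in $C^{\al/2}$. The length of the next step can then be chosen from the norms of the limiting solution. Finitely many steps cover $D(U,V)$.
\end{proof}

For $C^1$ data this is the classical solution of \cite{C86}. By (c), every solution is a limit of classical ones, and $r,\la,\nu,\Omega,\phi,\partial_u\phi,\partial_v\phi$ converge locally uniformly off $\Gamma$. Hence the double null form of \eqref{ES} holds there in the sense of distributions.

From now on $\la_0=1$. Along a cone, with $r$ as the parameter,
\begin{equation}\label{cone}
\begin{gathered}
r\partial_r\phi=\theta,\qquad\partial_r(r\mu)=(1-\mu)\theta^2,\\
r\partial_r\ka=(1+\ka)(\theta^2-\ka),\qquad r\partial_r\log|\nu|=\ka .
\end{gathered}
\end{equation}
Along a ray, with $\tau=-\log r$ as the parameter,
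\begin{equation}\label{ray}
\frac{d\log\La}{d\tau}=\ka,\qquad\frac{dh}{d\tau}=\ka\theta,\qquad\frac{dm}{d\tau}=-\frac r2(1-\mu)\Big(\frac{d\phi}{d\tau}\Big)^2 .
\end{equation}
Thus $\La\ge1$ increases along rays, $m$ decreases, and $r\le v-u$.

\section{Preliminary Bounds along Two Rays}\label{tworays}

Fix $c_0\in(0,1)$ and set
\begin{equation}\label{thresholds}
a_-=\frac{\sqrt\al}{2},\qquad a_+=\frac{2\sqrt\al}{c_0},\qquad a=100\,a_+ .
\end{equation}
We always take $\al$ sufficiently small in terms of $c_0$. Thus $a$ is small and $\al\le a^2$. The letter $C$ and the symbol $O(\cdot)$ involve universal constants only, unless stated otherwise.

In this section and the next, the datum on $[0,V]$ satisfies, for some $0<N\le4a_+$ and all intervals $I$,
\begin{equation}\label{modulus}
\osc_Ih_0\le\om(|I|),\qquad\om(t)=N\min(t,4)^\al .
\end{equation}
Define the \textit{effective amplitude}
\[
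A=\La\,\om(r\La).
\]
Initially $A=\om(v)\le a/2$. We call a solution \textit{controlled} on $D(U,V)$ if $A\le a$ there.

For $u<v'<v$, unprimed quantities are evaluated at $(u,v)$ and primed ones at $(u,v')$. We write $\si=\log(r/r')$.

\begin{proposition}\label{main}
A controlled solution satisfies $|\theta|\le2A$, together with
\begin{gather}
|\log(\La'/\La)|+|\log(A'/A)|\le Ca^2\si,\qquad v-u=(1+O(a^2))\,r\La,\label{E1}\\
\big|h-h'-\La\,(h_0(v)-h_0(v'))\big|\le Ca^2A\,\si e^{\si/8},\label{E2}\\
\big|\ka-\La^2\Var_{[u,v]}h_0\big|\le Ca^2A^2 .\label{E3}
\end{gather}
In particular $\ka\le A^2/2$.
\end{proposition}

\begin{proof}
On the initial cone $|\theta|\le\om(v)\le a$. By continuity in $U$, it suffices to prove the proposition under the extra assumption $|\theta|\le3a$, since the conclusion improves this to $2a$. Then \eqref{cone} gives
\begin{equation}\label{kappa}
\ka\le Ca^2,\qquad|\ka-\ka'|\le Ca^2\si .
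\end{equation}

\textit{Step 1: the rays separate.} Let $u$ increase with $v',v$ fixed. We have $\si=\tau'-\tau$ and $\partial_u\tau=|\nu|/r$. By the last equation of \eqref{cone},
\[
\frac{d\tau'}{d\tau}=\exp\int_{r'}^r(1-\ka)\frac{d\tilde r}{\tilde r}\ge e^{\si/2}.
\]
Hence $\si$ increases, and
\begin{equation}\label{separate}
\si\,d\tau\le2\,d\si .
\end{equation}

\textit{Step 2: the blue shift.} By \eqref{ray},
\[
d\log(\La'/\La)=\ka'\,d\si+(\ka'-\ka)\,d\tau .
\]
By \eqref{kappa} and \eqref{separate} the right side is $O(a^2)\,d\si$. Since $\La=\La'=1$ initially, $|\log(\La'/\La)|\le Ca^2\si$. The bound for $A'/A$ follows because $\al\le a^2$. Also
\[
v-u=\int_0^r\La'\,dr'=r\La\int_0^\infty\frac{\La'}{\La}\,e^{-\si}d\si=(1+O(a^2))\,r\La .
\]
This proves \eqref{E1}, and shows that $\La\om(v-u)=(1+O(a^2))A$.

\textit{Step 3: the scalar field.} Let $S=\sup|\theta|/A$ over $D(U,V)\setminus\Gamma$. It is finite, because $|\theta|\lesssim(v-u)^\al\lesssim A$ with constants depending on the solution. Put $H=h-h'$ and $H_0=h_0(v)-h_0(v')$. Since $\theta-\theta'=H-(\phi-\phi')$, equation \eqref{ray} gives
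\[
dH-\ka H\,d\tau=-\ka(\phi-\phi')\,d\tau+(\ka-\ka')\theta'\,d\tau-\ka'\theta'\,d\si .
\]
Between the two rays $|\theta|\le SAe^{\si/8}$, by \eqref{E1}. So $|\phi-\phi'|\le\si SAe^{\si/8}$. Using \eqref{kappa} and \eqref{separate} again,
\[
|d(H/\La)|\le Ca^2S\,\om(r\La)\,e^{\si/8}\,d\si .
\]
Let the index $1$ refer to an earlier time. By \eqref{separate}, $e^{\tau-\tau_1}\le(\si/\si_1)^2$. As $\La_1\le\La$, it follows that $\om(r_1\La_1)\le(\si/\si_1)^{2\al}\om(r\La)$. Integrating in $\si_1$, we get
\begin{equation}\label{withS}
|H-\La H_0|\le Ca^2SA\,\si e^{\si/8}.
\end{equation}
Now $\theta=\int_0^\infty He^{-\si}d\si$ and $|H_0|\le\om(v-u)$. Therefore $S\le1+Ca^2+Ca^2S$, and so $S\le2$. This proves $|\theta|\le2A$ and \eqref{E2}.

\textit{Step 4: the mass.} The identity $\partial_r(r\phi^2)=h^2-\theta^2$ shows that $\frac1r\int_0^r\theta^2dr'$ is the variance of $h$ for the probability measure $dr'/r=e^{-\si}d\si$. By \eqref{cone}, $\ka$ equals this variance times $1+O(a^2)$. By \eqref{E2}, replacing $h$ with $\La h_0$ changes the variance by $O(a^2A^2)$.

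It remains to change the measure to $dv'/(v-u)$. Its density with respect to $e^{-\si}d\si$ is $r\La'/(v-u)=e^{O(a^2(1+\si))}$. The two measures are therefore $O(a^2)$ apart in total variation. Since $\La\osc_{[u,v]}h_0\le2A$, this proves \eqref{E3}. Finally, $\Var\le\osc^2/4$ gives $\ka\le A^2/2$.
\end{proof}

We record two consequences. First, \eqref{E1} gives
\begin{equation}\label{harnack}
v-u\le2(v'-u)\quad\Longrightarrow\quad\si\le1\ \text{ and }\ |\log(A'/A)|\le Ca^2 .
\end{equation}
Second, along a ray,
\begin{equation}\label{Aode}
\frac{d\log(r\La)}{d\tau}=\ka-1\le-\frac12,\qquad
\frac{d\log A}{d\tau}=\begin{cases}(1+\al)\ka-\al,&r\La<4,\\ \ka,&r\La>4.\end{cases}
\end{equation}

\begin{lemma}\label{continue}
Let $U\le V$. Suppose that a solution is controlled on $D(U',V)$ for all $U'<U$, and that $\La$ is bounded there uniformly in $U'$. Then the solution extends to $D(\min(U+\ep,V),V)$ for some $\ep>0$.
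\end{lemma}

\begin{proof}
By Proposition \ref{local} it suffices to bound $[h(u,\cdot)]_\al$. Here constants may depend on $\al$ and $\sup\La$. With $s=v-u$ and $t=v-v'$ we have $r\sim s$ and $|\theta|\le2A\lesssim s^\al$. If $\si\le1$, then $\si\lesssim t/s$, and \eqref{E2} gives $|h-h'|\lesssim t^\al+s^{\al-1}t\lesssim t^\al$. If $\si\ge1$, then $t\gtrsim s$, and
\[
|h-h'|\le|\theta|+|\theta'|+\int_0^r|\theta|\,\frac{d\tilde r}{\tilde r}\lesssim s^\al\lesssim t^\al .\qedhere
\]
\end{proof}

\section{Refined Estimates for the Effective Amplitude}

\subsection{Behavior along a ray}
\begin{lemma}\label{regimes}
There is $\delta>0$, depending only on $c_0$, with the following property. Consider a ray segment in a controlled region, starting at $\tau=\tau_1$, on which $v-u\le3$.
\begin{itemize}
\item[(i)] If $A(\tau_1)\le a_-$, then $A\le e^{-\al(\tau-\tau_1)/2}A(\tau_1)$.
\item[(ii)] At a point where $\Var_{[u,v]}h_0\ge c_0^2\,\om(v-u)^2$, we have $\ka\ge c_0^2A^2/2$. If also $A\ge a_+$, then $d\log A/d\tau\ge\al$.
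\item[(iii)] Suppose that for some fixed $t\ge0$,
\[
\Var_{[u,v]}h_0\le(\delta^2+\rho)\,\om(v-u)^2,\qquad\rho=\min\Big(\frac{t}{v-u},\frac{v-u}{t}\Big),
\]
along the segment, where $\rho=0$ if $t=0$. Then $A\le2e^{-\al(\tau-\tau_1)/2}A(\tau_1)$.
\end{itemize}
In cases (i) and (iii), $\La$ grows along the segment by at most a factor depending only on $c_0$.
\end{lemma}

\begin{proof}
On the segment $r\La<4$. For (i), $\ka\le A^2/2$ and \eqref{Aode} give $d\log A/d\tau\le A^2-\al$. This is at most $-\al/2$ whenever $A\le a_-$.

For (ii), \eqref{E3} gives $\ka\ge(c_0^2-Ca^2)A^2$. It remains to note that $c_0^2a_+^2/2=2\al$.

For (iii), \eqref{E3} gives
\[
\frac{d\log A}{d\tau}\le Ca^2(\delta^2+a^2+\rho)-\al .
\]
The ratio $a^2/\al$ depends only on $c_0$. So we can choose $\delta$, and then $\al$, such that $Ca^2(\delta^2+a^2)\le\al/2$. By \eqref{E1} and the first part of \eqref{Aode}, $\int\rho\,d\tau\le C$. This proves (iii).

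In cases (i) and (iii), $\int\ka\,d\tau\le\int A^2d\tau\le4a^2/\al$, which gives the last assertion.
\end{proof}

\subsection{Estimates up to the Cauchy horizon}
\begin{proposition}\label{exterior}
Let $0<v_*<V$. Suppose that the solution exists on $D(V',V')$ for all $V'<v_*$, with $A\le a/2$. Then it exists on $D(U,V)$ for all $U<v_*$, with $A\le3a/4$. Moreover $(g,\phi)$ extends continuously, with $r>0$, across $\{u=v_*,\ v_*<v\le V\}$.
\end{proposition}

\begin{proof}
Suppose the solution is controlled on $D(U,V)$, where $U<v_*$. We improve the bound on $A$. For $v\le v_*$ we have $A\le a/2$ by continuity. If $0<v-v_*\le v_*-u$, then \eqref{harnack} with $v'=v_*$ gives $A\le e^{Ca^2}a/2$.

If $v-v_*>v_*-u$, follow the ray back to $u_1=\max(0,2v_*-v)$. There $A\le e^{Ca^2}a/2$, by the previous case or by the initial bound. Since $v-u_1\le2(v-u)$, \eqref{E1} and \eqref{Aode} show that
\begin{equation}\label{shorttime}
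\tau(u,v)-\tau(u_1,v)\le2 .
\end{equation}
So $A$ grows by at most a further factor $e^{Ca^2}$. In all cases $A\le3a/4$.

Next fix $U'<v_*$ and let $U\le U'$. For $v\le(U'+v_*)/2$, $\La$ is bounded by compactness. For larger $v$, the difference $v-u$ is bounded below, and so $\La=A/\om(r\La)$ is bounded. Lemma \ref{continue} and continuity in $U$ now give the first assertion.

Fix $v_1\in(v_*,V)$ and consider $v\in[v_1,V]$. As $u\to v_*$, $\La$ stays bounded and $r$ stays bounded below. The functions $r,\la,m,\phi$ are Lipschitz in $v$, uniformly in $u$, by \eqref{cone} and \eqref{E1}. The first three are monotone along rays. The range of $\tau$ is finite and $\int(d\phi/d\tau)^2d\tau<\infty$ by \eqref{ray}, so $\phi$ converges along rays as well. Thus all four functions converge uniformly as $u\to v_*$.

Replace $u$ by $\tilde u=-r(u,V)$. By \eqref{constraints} and \eqref{cone}, the new lapse is
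\[
\tilde\Omega^2=\frac{4\la}{1-\mu}\exp\Big(-\int_v^V\frac{\ka\la}{r}\,dv'\Big).
\]
It has a positive continuous limit. Continuing $\tilde\Omega$, $r$ and $\phi$ as functions independent of $\tilde u$ gives the extension.
\end{proof}

\section{Formation of Stable Naked Singularities}

We now prove Theorem \ref{stable}. Take $c_0=c/4$ and $N=2a_+$. Let $\delta\le c/2$ be as in Lemma \ref{regimes}. The datum is $h_0=a_+(w+y)$, and it satisfies \eqref{modulus} on $[0,\infty)$. The triangle inequality for standard deviations gives
\begin{equation}\label{rough}
\Var_{[u,v]}h_0\ge c_0^2\,\om(v-u)^2\qquad(1\le u<v\le2).
\end{equation}
Now let $u\le1$, $u<v\le2$, and $t=\max(v-1,0)$. On $[u,v]$ the function $w$ vanishes outside an interval of length $t$, on which $|w|\le t^\al$. Hence
\begin{equation}\label{quiet}
\Var_{[u,v]}h_0\le\Big(\delta^2+\frac{t}{v-u}\Big)\om(v-u)^2 .
\end{equation}

Let $v_*$ denote the supremum of those $V\le2$ for which the solution exists and is controlled on $D(V,V)$. It is positive by Proposition \ref{local}. We shall see that it is the number $v_*(h_0)$ of the introduction.

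\subsection{Upper bounds for $A$}
Let $v<v_*$. For $u\le1$, \eqref{quiet} and Lemma \ref{regimes}(iii) give $A\le2\om(v)\le8a_+$. We claim that
\begin{equation}\label{upper}
A(u,v)\le a_+\qquad(1\le u<v<v_*).
\end{equation}
If this failed at a point, then by \eqref{rough} and Lemma \ref{regimes}(ii), $A$ would increase along the rest of the ray. But the ray ends at a point of $\Gamma$ where $\La$ is finite and $r=0$, so $A\to0$. This proves \eqref{upper}, and hence $A\le a/2$ for all $v<v_*$.

It also follows that $v_*\le3/2$. Otherwise, at $(u,v)=(1,\frac32)$ we would have $\La\ge1$ and $r\La\ge\frac14$, so $A\ge4^{-\al}N>a_+$, contradicting \eqref{upper}.

Proposition \ref{exterior} now applies for every $V$. The solution exists on all of $\{u<v_*\}$, with $A\le3a/4$, and it extends continuously across $\{u=v_*,\ v>v_*\}$. In particular $\mu\le a^2$ everywhere.

\subsection{Lower bounds for $A$}
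We claim that
\begin{equation}\label{lower}
A(u,v_*)\ge a_-\qquad(0\le u<v_*).
\end{equation}
Suppose $A(u_0,v_*)<a_-$. Choose $0<\ep<\min(\frac12,v_*-u_0)$ so that $A(u_0,v)<a_-$ for $|v-v_*|\le\ep$, and put $V=v_*+\ep$. Assume the solution is controlled on $D(U,V)$, with $U\ge u_0$.

On the rays with $|v-v_*|\le\ep$, Lemma \ref{regimes}(i) shows that for $u\ge u_0$ we have $A\le a_-$, and that $\La$ is bounded independently of $U$. On the rays with $v\le v_*-\ep$, we have $A\le a/2$, and $\La$ is bounded by compactness. For $u\le u_0$ we already know that $A\le3a/4$. By Lemma \ref{continue} and continuity in $U$, the solution exists and is controlled on $D(V,V)$. This contradicts the definition of $v_*$, and proves \eqref{lower}.

If $v_*\le1$, then \eqref{quiet} and Lemma \ref{regimes}(iii) would give $A(u,v_*)\to0$ as $u\to v_*$. So $v_*>1$. For $1\le u<v_*$, \eqref{rough} and Lemma \ref{regimes}(ii) now give
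\[
\ka(u,v_*)\ge\tfrac12c_0^2a_-^2=\tfrac18c_0^2\,\al .
\]
On this ray $\la=\om(r\La)/A$, with $a_-\le A\le a_+$ and $r\La=(1+O(a^2))(v_*-u)$. This proves \eqref{rates}. Since $\mu$ does not tend to zero along the ray, there is no solution on $D(v_*,v_*)$. Thus $(v_*,v_*)$ is the first singularity.

\subsection{Incompleteness of null infinity}
Let $M<\infty$ be the total mass of the datum, and let $v\ge3$ and $u<v_*$. Here \eqref{shorttime} holds with $u_1=0$, so $r\ge e^{-2}v$. Thus $r\to\infty$ on every cone. Since $m\le M$, we have $\ka\le CM/v$ along the ray, and therefore
\[
\partial_v(v-r)=1-\la\le\log\La\le\frac{CM}{v}\log\frac vr\le\frac{CM}{v^2}\,(v-r).
\]
By Gr\"onwall's inequality, $v-r$ is bounded uniformly in $u<v_*$ and $v\ge3$.

The vector $\partial_u$ is parallel along the initial cone. The incoming null geodesic with this initial tangent has affine length
\[
\int_0^{v_*}\frac{\Omega^2(u,v)}{\Omega^2(0,v)}\,du\le2\int_0^{v_*}|\nu(u,v)|\,du=2\lim_{u\to v_*}\big(v-r(u,v)\big).
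\]
Here we used $\Omega^2=4\la|\nu|/(1-\mu)$, $\la\le1$, $\mu\le\frac12$ and $|\nu(0,v)|\ge1$. These lengths stay bounded as $v\to\infty$, so $\mathcal I^+$ is incomplete. This proves Theorem \ref{stable}. \qed

\section{Perturbations of General Collapsing Solutions}\label{general}

We now prove Theorem \ref{dense}. We use the following known result; see \cite[Section 2]{C99}, where $\log\La$ is called $\gamma$, and also \cite{AT}.

\medskip
\noindent\textit{If $f\in C^1$ and $v_*=v_*(f)<\infty$, then the solution extends to $\{v=v_*,\ u<v_*\}$, and $\La(u,v_*)\to\infty$ as $u\to v_*$.}

\medskip
\noindent Since $\La$ increases along rays, it follows that $\La(v,v)\to\infty$ as $v\to v_*$.

\subsection{The perturbation}
Let $\chi\not\equiv0$ be smooth, $1$-periodic, and zero near the integers. Put
\[
P(z)=|z|^\al\chi(\log|z|)\quad\text{for }-1<z<0,\qquad P(z)=0\quad\text{otherwise}.
\]
If $\|\chi\|_{C^1}$ is small enough, then for all $\al\in(0,\frac14]$,
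\begin{equation}\label{Pbounds}
|P(z)|\le\tfrac14\min(1,|z|^\al),\qquad|P'(z)|\le\tfrac14|z|^{\al-1},\qquad[P]_\al\le\tfrac14 .
\end{equation}
For the last bound, use the size of $P$ when $|z-z'|\ge\frac12\max(|z|,|z'|)$, and the size of $P'$ otherwise.

For $0<t\le1$, the quantity $t^{-2\al}\Var_{[-t,0]}P$ is a positive continuous function of $(\al,\log t \bmod 1)$ on the compact set $[0,\frac14]\times\mathbb R/\mathbb Z$. So there is $c_0\in(0,1)$, independent of $\al$, with
\begin{equation}\label{Pvar}
\Var_{[-t,0]}P\ge4c_0^2\,t^{2\al}\qquad(0<t\le1).
\end{equation}
Fix this $c_0$, and then fix $\al$ as in Section \ref{tworays}.

Choose $v_1<v_*(f)$ with $\La(v_1,v_1)$ large. On $D(v_1,v_1)$ the function $h$ is Lipschitz in $v$, so $\mu\le C_fr^2$ for some $C_f$. Choose $u_1<v_1$ so close to $v_1$ that, with $\La_1=\La(u_1,v_1)$ and $R_1=r(u_1,v_1)$,
\begin{equation}\label{u1}
\La_1\ge\tfrac12\La(v_1,v_1),\qquad C_fR_1^2\le10^{-3},\qquad\osc_{[u_1,v_1]}h(u_1,\cdot)\le a_-/100 .
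\end{equation}
For small $\ep>0$ and $N\in[a_-/4,4a_+]$, define
\[
v_c=v_1+\ep\La_1,\qquad v_2=v_1+2\ep\La_1,\qquad p_N(v)=\frac{N}{\La_1}P\Big(\frac{v-v_c}{\ep\La_1}\Big).
\]
By \eqref{Pbounds}, $\int|p_N'|\le a_+/(\al\La_1)$. We fix $v_1$ so that this is less than $\ep_0$. We will show that for small $\ep$ some $N$ makes $h_0=f+p_N$ locally naked. The solution is unchanged for $v\le v_1$.

\subsection{Estimates up to the cone $u=u_1$}
In this subsection constants may depend on everything fixed so far, but not on $\ep$ or $N$.

Consider the strip $0\le u\le u_1$, $v_1\le v\le v_2$, where $r\ge R_1$. Suppose $|\log\la|+|h|\le B$ on the part of the strip where the solution is known to exist. By \eqref{constraints}, the functions $r,\phi,G,\bar G$, and hence $K$, are Lipschitz in $v$ with a constant $C_B$. So they lie within $C_B\ep$ of their values on $v=v_1$. From \eqref{evolution},
\begin{equation}\label{transport}
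\log\la=-\int_0^uK\,du',\qquad\la h=h_0-\int_0^u\phi K\la\,du' .
\end{equation}
It follows that $|\log\la|+|h|\le B_0+C_B\ep$, with $B_0$ independent of $B$. We take $B=B_0+1$ and $\ep$ small, which improves the assumed bound.

By \eqref{transport}, $\la$ and $\la h-h_0$ are Lipschitz in $v$, uniformly in $\ep$ and $N$. In particular $[h(u,\cdot)]_\al$ is bounded for each $\ep$. By Proposition \ref{local}, the solution exists on $D(u_1,v_2)$.

We now restart the problem from the cone $u=u_1$, dividing all lengths by $\ep$. The new radial coordinate on that cone is $x=r(u_1,v)/\ep$. The rays $v_1,v_c,v_2$ correspond to
\[
R=R_1/\ep,\qquad x_c=R+1+O(\ep),\qquad x_2=R+2+O(\ep).
\]
Let $z=(v-v_c)/(\ep\La_1)$. On $[R,x_2]$ the function $q=dz/dx=\La(u_1,v)/\La_1$ equals $1+O(\ep)$ and has Lipschitz constant $O(\ep)$. The new datum is
\[
\tilde h_0(x)=Nq(x)P(z(x))+\ell(x),\qquad0\le x\le x_2,
\]
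where the first term vanishes for $x\le R$. The function $\ell$ has Lipschitz constant $O(\ep)$, and its total oscillation is at most $a_-/100+O(\ep)$.

For small $\ep$, \eqref{Pbounds} and \eqref{Pvar} show that $\tilde h_0$ satisfies \eqref{modulus}, and that
\begin{align}
\Var_{[x,x_c]}\tilde h_0&\ge c_0^2\,\om(x_c-x)^2&&(0<x_c-x\le\tfrac34),\label{cuspvar}\\
|\tilde h_0'(x)|&\le N(x_c-x)^{\al-1}&&(\text{for a.e.\ $x$ with } 0<x_c-x\le4).\label{cuspder}
\end{align}
Fix such an $\ep$. From now on $(u,v)$, $r$, $\La$ and $A$ refer to the restarted problem. Thus the initial cone is again $u=0$, with $v=x$ and $\La=1$ on it.

\subsection{Estimates after the cone $u=u_1$}
\begin{lemma}\label{inner}
Suppose the restarted solution is controlled on $D(U,x_c)$, where $U<x_c$.
\begin{itemize}
\item[(i)] Wherever $v\le R$ or $v-u\ge\frac14$, we have $\La\le1.1$, and so $A\le2N$.
\item[(ii)] If $A\le8a_+$ on the ray $v=x_c$, then $A\le32a_+$ on $D(U,x_c)$. Moreover $\La$ is bounded in terms of a positive lower bound for $x_c-U$.
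\end{itemize}
\end{lemma}

\begin{proof}
For $v\le R$ the solution is the unperturbed one, and $\mu\le C_f\ep^2r^2$. By \eqref{u1}, $\int\ka\,d\tau\le10^{-3}$ along these rays.

Let $R\le v\le x_c$. For $u\le R$, integrate the mass equation in \eqref{cone} from $(u,R)$ to $(u,v)$. Since $|\theta|\le2a$ and the radius increases by at most $2$, we get $2m\le C_f\ep^2r^3+Ca^2$. For $u\ge R$ we have $r\le2$ and $\ka\le Ca^2$. In both cases
\[
\ka\le2C_f\ep^2r^2+Ca^2/r .
\]
Integrating against $dr/r$ over $\frac18\le r\le R+2$ gives $\log\La\le C_f(R_1+2\ep)^2+Ca^2$. So $\La\le1.1$ as long as $r\ge\frac18$. By \eqref{E1}, $v-u<\frac14$ when $r=\frac18$. This proves (i).

For (ii), it remains to consider a ray $v=x_c-t>R$, where $0<t\le2$. As long as $v-u\ge t$, \eqref{harnack} gives $A(u,v)\le2A(u,x_c)\le16a_+$. Once $v-u\le t$, \eqref{cuspder} gives
\[
\Var_{[u,v]}\tilde h_0\le\big(Nt^{\al-1}(v-u)\big)^2\le\frac{v-u}{t}\,\om(v-u)^2 .
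\]
Lemma \ref{regimes}(iii) then yields $A\le32a_+$, and $\La$ grows by only a bounded factor on this last part of the ray. On the first part $v-u\ge\frac12(x_c-U)$, so $\La=A/\om(r\La)$ is bounded as claimed.
\end{proof}

By Lemmas \ref{inner} and \ref{continue}, the solution continues in $u$, with $A\le a/2$, as long as $u<x_c$ and $A\le8a_+$ on the ray $v=x_c$. For every $N$ it therefore reaches $u=x_c-\frac12$, and there
\begin{equation}\label{start}
N/2\le A(x_c-\tfrac12,x_c)\le2N .
\end{equation}

\subsection{The choice of $N$}
Let $E_+$ be the set of $N\in[a_-/4,4a_+]$ with the following property: for some $U\in(x_c-\frac34,x_c)$, the solution exists on $D(U,x_c)$ with $A<a$, and $A(U,x_c)>a_+$. Define $E_-$ in the same way, with $A(U,x_c)<a_-$.

Both sets are relatively open. This follows from Proposition \ref{local}(c) in the original coordinates, since $A$ and the new coordinates depend continuously on the solution and on $N$. They are disjoint, by \eqref{cuspvar} and Lemma \ref{regimes}(i),(ii): on the ray $v=x_c$, $A$ increases once it exceeds $a_+$, and decreases once it is below $a_-$. By \eqref{start}, $4a_+\in E_+$ and $a_-/4\in E_-$. Since an interval is connected, some $N$ lies in neither set.

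For this $N$, as long as the solution exists with $A<a$, we have
\[
a_-\le A(u,x_c)\le a_+\qquad(x_c-\tfrac34<u<x_c).
\]
Hence it exists on $D(U,x_c)$ for all $U<x_c$, with $A\le a/2$. By \eqref{cuspvar} and Lemma \ref{regimes}(ii), $\ka\ge c_0^2\al/8$ on the final part of the ray $v=x_c$. So $(x_c,x_c)$ is the first singularity. Proposition \ref{exterior}, with $V=x_2$, shows that it is locally naked.

Finally, return to the original coordinates. The datum $f+p_N$ is $C^1$ on $[0,v_c)$, so the solution is classical for $v<v_c$. By \eqref{transport}, $\la$ and $\la h-h_0$ are locally Lipschitz in $v$ away from $\Gamma$. Thus $h$ is absolutely continuous on every cone $u<v_c$, and the solution is the one of bounded variation given by \cite{C93}. This proves Theorem \ref{dense} and Corollary \ref{nointerior}. \qed

\section{A Case Study: The Weierstrass Function}\label{case}

Let $b=4^{1/\al}$. For arbitrary phases $\vartheta_j$, put
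\[
W(v)=\sum_{j\ge0}4^{-j}\cos(b^jv+\vartheta_j).
\]
Define $w=\frac1{15}(W-W(1))$ on $[1,2]$. Extend it linearly on $[2,3]$ so that $w(3)=0$, and by zero elsewhere. The estimates below are of classical type. What matters is that their constants do not depend on $\al$.

\begin{proposition}\label{weierstrass}
For all sufficiently small $\al$ and all phases, $w$ is $c$-rough with $c=1/720$.
\end{proposition}

\begin{proof}
Let $I$ be an interval of length $t\le1$. Choose $k\ge0$ with $b^{-k-1}<t\le b^{-k}$, so that $4^{-k-1}<t^\al\le4^{-k}$. Let $L$ be the sum of the terms of $W$ with $j\le k$. Then $|L'|\le2(b/4)^k\le2\cdot4^{-k}/t$, and therefore
\[
\osc_IW\le2\cdot4^{-k}+2\sum_{j>k}4^{-j}\le3\cdot4^{-k}\le12\,t^\al .
\]
Since $|W-W(1)|\le8/3$, it follows that $|w|\le\frac12$ and $[w]_\al\le1$.

For the lower bound, let $n=k+2$ and $\psi=\cos(b^nv+\vartheta_n)$, so that $b^nt>b$. We compute covariances with $\psi$ on $I$. The mean of $\psi$ is $O(1/b)$. Integration by parts shows that $L$ contributes $O(4^{-k}/b)$. Each term with $j>k$ and $j\ne n$ contributes $O(4^{-j}/b)$. The term $j=n$ contributes $4^{-n}(\frac12+O(1/b))$.

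For large $b$, the covariance of $W$ with $\psi$ is thus at least $4^{-n}/3$. As $|\psi|\le1$, the Cauchy--Schwarz inequality gives
\[
(\Var_IW)^{1/2}\ge4^{-n}/3\ge t^\al/48 .
\]
Dividing by $15$ finishes the proof.
\end{proof}

Together with Theorem \ref{stable}, this proves Corollary \ref{wcc}. Explicitly, for small $\al$ the compactly supported datum $h_0=5760\sqrt\al\,w$ forms a naked singularity for every choice of the phases, and so does every datum in a ball around it in $X^\al$.

\begin{thebibliography}{99}

\bibitem{AT} X. An and H. K. Tan, \textit{A proof of weak cosmic censorship conjecture for the spherically symmetric Einstein-Maxwell-charged scalar field system}, arXiv:2402.16250.

\bibitem{AZ} X. An and R. Zhang, \textit{Polynomial blow-up upper bounds for the Einstein-scalar field system under spherical symmetry}, Comm. Math. Phys. 376 (2020).

\bibitem{BD} C. Bonatti and L. J. D\'iaz, \textit{Persistent nonhyperbolic transitive diffeomorphisms}, Ann. of Math. 143 (1996), 357--396.

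\bibitem{C86} D. Christodoulou, \textit{The problem of a self-gravitating scalar field}, Comm. Math. Phys. 105 (1986), 337--361.

\bibitem{C91} D. Christodoulou, \textit{The formation of black holes and singularities in spherically symmetric gravitational collapse}, Comm. Pure Appl. Math. 44 (1991), 339--373.

\bibitem{C93} D. Christodoulou, \textit{Bounded variation solutions of the spherically symmetric Einstein-scalar field equations}, Comm. Pure Appl. Math. 46 (1993), 1131--1220.

\bibitem{C94} D. Christodoulou, \textit{Examples of naked singularity formation in the gravitational collapse of a scalar field}, Ann. of Math. 140 (1994), 607--653.

\bibitem{C99} D. Christodoulou, \textit{The instability of naked singularities in the gravitational collapse of a scalar field}, Ann. of Math. 149 (1999), 183--217.

\bibitem{C99b} D. Christodoulou, \textit{On the global initial value problem and the issue of singularities}, Class. Quantum Grav. 16 (1999), A23--A35.

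\bibitem{Cic} S. Cicortas, \textit{Weak cosmic censorship for the circularly symmetric Einstein-scalar field system in $2+1$ dimensions}, arXiv:2605.19143.

\bibitem{CK} S. Cicortas and C. Kehle, \textit{Discretely self-similar exterior-naked singularities for the Einstein-scalar field system}, arXiv:2412.09540.

\bibitem{Li} J. Li, \textit{Interior instability of naked singularities of a scalar field}, arXiv:2508.07655.

\bibitem{LL} J. Liu and J. Li, \textit{A robust proof of the instability of naked singularities of a scalar field in spherical symmetry}, arXiv:1710.02922.

\bibitem{S1} J. Singh, \textit{A construction of approximately self-similar naked singularities for the spherically symmetric Einstein-scalar field system}, arXiv:2210.11325.

\bibitem{S2} J. Singh, \textit{High regularity waves on self-similar naked singularity interiors: decay and the role of blue-shift}, arXiv:2402.00062.

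\bibitem{SZ} J. Singh and W. Zheng, \textit{Nonlinear stability of continuously self-similar naked singularities for the Einstein-scalar field equations II: linearized stability}, arXiv:2605.16095.

\bibitem{Z} W. Zheng, \textit{Nonlinear stability of continuously self-similar naked singularities for the Einstein-scalar field equations I: main results}, arXiv:2605.16235.

\end{thebibliography}

\end{document}
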